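\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Scattering with slowly decaying random data]{Scattering for nonlinear Schr\"odinger equations with slowly decaying random data, down to the critical rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

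\begin{abstract}
We study Galilean invariant nonlinear Schr\"odinger equations on $\R^d$, $d\ge3$, with random data of infinite mass, of size $|x|^{-\kappa}$ at infinity. For polynomial nonlinearities vanishing to order $p\ge3$, small data give global scattering solutions with overwhelming probability as soon as $\kappa>\frac1{p-1}$. For detuned quadratic systems on $\R^3$, the condition is $\kappa>\frac12$. In the same range, the final data problem is almost surely solvable without any smallness. The exponents are sharp: below them, the stability estimate fails.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A small solution of a nonlinear dispersive equation is expected to spread out and to behave in the end like a linear wave. This requires the data to vanish at infinity, since waves would otherwise keep arriving from far away. How fast they must vanish is a basic question of scattering theory.

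For coherent data the threshold is dictated by scaling. For incoherent data, made of many wave packets with independent amplitudes, much slower decay should suffice. In the linear theory, Bourgain showed that randomness halves the decay required of a potential. In the nonlinear theory, the probabilistic scattering results known to us concern data of finite mass or close to it, and the threshold was not known.

In this paper we find this threshold for Galilean invariant polynomial equations, and we prove scattering in the whole range above it. For the cubic equation on $\R^3$, it is $|x|^{-1/2}$, whereas scaling gives $|x|^{-1}$ and finite mass requires $|x|^{-3/2}$.

\subsection{The equation, the data, and the critical decay}

Let $d\ge3$ and $\cA=\{\pm1,\dots,\pm J\}$. Each unknown $u_a:\R\times\R^d\to\mathbb C$, $1\le a\le J$, has a mass $m_a\in\R\setminus\{0\}$ and an internal energy $\mu_a\in\R$. We set $u_{-a}=\overline{u_a}$, $m_{-a}=-m_a$, $\mu_{-a}=-\mu_a$, and consider
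\begin{equation}\label{eq}
i\partial_tu_a+\frac{1}{2m_a}\Delta u_a-\mu_au_a=\sum_{j=p}^{D}\sum_{b\in\cA^j}\lambda_{a,b}\,u_{b_1}\cdots u_{b_j},\qquad 2\le p\le D.
\end{equation}
Conjugating gives the same equation for $a<0$, with $\lambda_{-a,-b}=-\overline{\lambda_{a,b}}$. We always assume that $d=3$ if $p=2$, and that the equation is Galilean invariant:
\begin{equation}\tag{G}\label{G}
\lambda_{a,b}\ne0\quad\Longrightarrow\quad m_a=m_{b_1}+\dots+m_{b_j}.
\end{equation}
For the initial value problem, we also ask that quadratic terms be detuned:
\begin{equation}\tag{Q}\label{Q}
\lambda_{a,b}\neq0,\ b\in\cA^2\quad\Longrightarrow\quad \mu_a\ne\mu_{b_1}+\mu_{b_2}.
\end{equation}
This condition does not exclude resonances. The two main examples are
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\Delta u=\pm|u|^{p-1}u,\qquad p\ge3\text{ odd},
\end{equation}
and the system for second harmonic generation, or for atom-molecule conversion,
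\begin{equation}\label{shg}
i\partial_tu+\tfrac12\Delta u=\bar uv,\qquad i\partial_tv+\tfrac14\Delta v-\mu v=\tfrac12u^2\qquad\text{on }\R^3.
\end{equation}
The latter satisfies \eqref{Q} if $\mu\neq0$, and has three-wave resonances if $\mu>0$.

We call a family $(\varphi_n)_{n\in\mathbb Z^d}$ \emph{admissible} if
\begin{equation}\label{adm}
\operatorname{supp}\varphi_n\subset B(n,d),\qquad \|\partial^\alpha\varphi_n\|_{L^\infty}\le C_\alpha\jb n^{-\kappa}\quad\text{for all }\alpha.
\end{equation}
Given admissible families $(\varphi_{a,n})_n$ and independent standard complex Gaussians $g_{a,n}$, $a>0$, our data are
\[
U_a=\sum_{n\in\mathbb Z^d}g_{a,n}\varphi_{a,n},\qquad U_a^L=\sum_{|n|\le L}g_{a,n}\varphi_{a,n}.
\]
For $a<0$ we take conjugates. An example is Murphy's randomization \cite{M} of any function whose derivatives are all $O(\jb x^{-\kappa})$. In general $U$ has infinite mass when $\kappa\le d/2$.

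The threshold can be guessed as follows. At distance $R$ from the origin the field has size $R^{-\kappa}$, and a wave crosses this region in time $R$.
\begin{itemize}
\item If $p\ge3$, the wave sees a potential of size $R^{-\kappa(p-1)}$, whose total effect is $R^{1-\kappa(p-1)}$.
\item If $p=2$, the potential has a random sign, and acts only after the kinetic time $R^{2\kappa}$. Its total effect is $R^{1-2\kappa}$.
\end{itemize}
In both cases the effects are summable over dyadic $R$ exactly when
\begin{equation}\label{kappa}
\kappa>\frac1q,\qquad\text{where }q=\max(2,p-1).
\end{equation}

\subsection{Background}

\subsubsection{Deterministic data}
Small data scattering goes back to Strauss \cite{St}. Cazenave and Weissler \cite{CW} constructed global solutions for data with the scale invariant decay $|x|^{-2/(p-1)}$. For slower decay, the available results concern well-posedness rather than asymptotics, see \cite{DSS,Sc,Kl}. Quadratic systems were studied in \cite{HOT}, and their scattering theory on $\R^3$ in \cite{HM}, for data with $|x|^{1/2}u_0\in L^2$.

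\subsubsection{Random data}
Randomization has mostly been used to lower the regularity of the data \cite{B96,BOP}. In that direction, Deng, Nahmod and Yue identified the probabilistic scaling and reached it on the torus \cite{DNY1,DNY2}. Condition \eqref{kappa} plays the same role for decay at infinity.

The closest works are the following. Murphy \cite{M} introduced randomization in physical space and solved the final data problem in $L^2$. Nakanishi and Yamamoto \cite{NY} extended this to systems, including \eqref{shg} with $\mu=0$. Shen and Wu \cite{SW} obtained almost sure scattering for $L^2$ initial data. Burq and Thomann \cite{BT}, and Burq, Koch, Visciglia and Tzvetkov \cite{BKVT}, use Hermite expansions and the lens transform, which allow data somewhat outside $L^2$. These papers treat rough or large data, which we do not. To our knowledge, none of the existing results approaches \eqref{kappa}.

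\subsubsection{Related problems}
Bourgain \cite{B02} constructed wave operators on $\mathbb Z^2$ for random potentials of size $|x|^{-\kappa}$, $\kappa>\frac12$. Black, Drogin and Hern\'andez \cite{BDH} showed that the noncommutative Khintchine inequality can replace diagrammatic estimates for random potentials. In wave turbulence, random solutions were constructed almost up to the kinetic time in \cite{CG,DH}. This was done in \cite{ACG} for quadratic equations with spatially localized data, for times shorter than the crossing time.

\subsection{Statement of the main results}

Let $S_a(t)=\exp\big(it(\frac{\Delta}{2m_a}-\mu_a)\big)$. The \emph{profile} of a solution is $f_a(t)=S_a(-t)u_a(t)$. We set $r=dq$ and $s=\lfloor d/2\rfloor+1$.

\begin{theorem}\label{main}
Assume \eqref{G}, \eqref{Q} and $\kappa>1/q$. There is a random variable $K\ge1$, with $\mathbb P(K>y)\le Ce^{-cy^c}$ for some $c,C>0$, such that the following holds for all $0<\eps\le1/K$.
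\begin{enumerate}
\item For every $L\in\{1,2,4,\dots\}$, the $H^s$ solution $u^L$ of \eqref{eq} with data $\eps U^L$ is global and scatters in $H^s$.
\item As $L\to\infty$, $u^L$ converges in $L^{2D}_{loc}(\R;L^\infty)$ to a distributional solution $u$ with data $\eps U$. The profiles $f^L$ converge to the profile $f$ of $u$ in $C_b(\R;L^r)$.
\item The limits $f^\pm=\lim_{t\to\pm\infty}f(t)$ exist in $L^r$, and
\begin{equation}\label{stab}
\sup_{t}\|f(t)-\eps U\|_{L^r}+\sup_{t,L}\|f^L(t)-\eps U^L\|_{L^r}\le K\eps^p.
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{final}
Assume \eqref{G} and $\kappa>1/q$. Almost surely, there exist $T_0$ and a solution $u\in L^{2D}_{loc}([T_0,\infty);L^\infty)$ of \eqref{eq} whose profile is continuous in $L^r$ and tends to $U$ in $L^r$ as $t\to\infty$. It is a limit of $H^s$ solutions on $[T_0,\infty)$ with final data $U^L$.
\end{theorem}

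\begin{remark}
Randomness is essential. The focusing cubic equation on $\R^3$ has solitons with data $\lambda Q(\lambda x)$. As $\lambda\to0$, these are $O(\lambda^{1-\kappa}\jb x^{-\kappa})$ together with all their derivatives, for any $\kappa<1$.
\end{remark}

\begin{remark}
The solution in Theorem \ref{main} is singled out as the limit of the finite mass solutions. We do not claim unconditional uniqueness.
\end{remark}

\subsection{Strategy of the proof}

We write the profile as a truncated Dyson series plus a remainder,
\[
f=\sum_{k\le N}\eps^kf^{(k)}+w,
\]
and find $w$ by a contraction based on a bound for the random linearized operator. This is the scheme of \cite{CG,DH,ACG}. The first terms have infinite mass, but each interaction gains a power of the distance to the origin. The error therefore lies in $H^s$ once $N$ is large.

Everything rests on one estimate, Proposition \ref{exp}: each term of the series, viewed as a potential, acts on linear waves through an operator which is summable over dyadic times. The proof is by induction on the order. As in \cite{B96,DNY1}, we freeze all Gaussians but one, and regard the term as a random operator applied to the remaining one.

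\subsection{Failure below the critical decay}

\begin{proposition}\label{sharp}
Consider \eqref{nls}, or \eqref{shg} with $\mu>0$ and $v(0)=0$. Let $\varphi\in C_c^\infty(B(0,d))$ satisfy $\int\varphi\ne0$, and let $U^L=\sum_{|n|\le L}\jb n^{-\kappa}g_n\varphi(\cdot-n)$. Below, brackets pair the $u$ component with $\varphi$ in $L^2$.
\begin{enumerate}
\item If $0<\kappa\le1/q$, the Dyson term of order $q+1$ for the data $U^L$ satisfies $\E|\jb{f^{(q+1)}(\infty),\varphi}|^2\to\infty$ as $L\to\infty$.
\item If $0<\kappa<1/q$ and $0<\theta<1$, there is $c>0$ with the following property. For every small $\eps$ there is $L$ such that, with probability at least $c$, the solution with data $\eps U^L$ scatters and $|\jb{f^+-\eps U^L,\varphi}|\ge\eps^{1+\theta}$.
\end{enumerate}
\end{proposition}

Thus \eqref{stab} is false for $\kappa<1/q$, even when tested against a fixed function. We do not describe the infinite mass solution for $\kappa\le1/q$. One expects a long range phase for \eqref{nls}, and complete damping for \eqref{shg}.

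\subsection{Difficulties: the core and the self-energy}

The data involve all spatial scales, and the largest amplitudes sit near the origin. We must show that waves from this core disperse, although they cross a random medium which extends arbitrarily far. Their scattered part is Gaussian in the outer noise, and is easy to handle. Their mean part has been modified by the outer noise through Wick contractions, and could a priori refocus. Lemma \ref{loc} rules this out: by Galilean invariance, a contracted pair does not displace the wave.

The remainder is a second difficulty, since it does not decay in $L^2$ and only a very small spatial weight can be propagated. Quadratic terms on $\R^3$ are then borderline. This is the only place where \eqref{Q} is used; a gap at zero frequency plays a similar role in \cite{ACG}.

\section{Notations}

\subsection{Parameters}
Outside Section \ref{sec:sharp} we assume $1/q<\kappa\le1$, which is no loss, and we set
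\[
\delta=\tfrac13\big(\kappa-\tfrac1q\big),\qquad\gamma=\tfrac\delta2,\qquad\eta=\tfrac{\delta}{40}.
\]
The letters $T,R,L$ denote elements of $\{1,2,4,\dots\}$. We write $\Lambda_1=\{n\in\mathbb Z^d:|n|\le1\}$ and $\Lambda_R=\{n\in\mathbb Z^d:R/2<|n|\le R\}$ for $R\geq2$. Implicit constants never depend on $T,R,L,\eps$. They may depend on the equation, on $\kappa$, on the $C_\alpha$, on the order of the expansion and on moment exponents.

\subsection{Probability}
The norm of $L^\varrho(\Omega)$ is $\|\cdot\|_\varrho$. We use two classical facts. First, a polynomial $X$ of degree at most $k$ in Gaussians, with values in a normed space, satisfies \cite{DG}
\begin{equation}\label{hyp}
\big\|\,\|X\|\,\big\|_\varrho\le C_k\varrho^{k/2}\big\|\,\|X\|\,\big\|_2,\qquad\varrho\ge2.
\end{equation}
Second, let $\mathfrak S^\varrho$ be the Schatten class, $2\le\varrho<\infty$. For finitely many operators $X_n$ on a Hilbert space and independent standard Gaussians $g_n$, the noncommutative Khintchine inequality \cite{LP} reads
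\begin{equation}\label{nck}
\Big\|\,\big\|\sum g_nX_n\big\|_{\mathfrak S^\varrho}\Big\|_\varrho\lesssim\big\|\big(\sum X_n^*X_n\big)^{1/2}\big\|_{\mathfrak S^\varrho}+\big\|\big(\sum X_nX_n^*\big)^{1/2}\big\|_{\mathfrak S^\varrho}.
\end{equation}

\subsection{Spaces in $x$}
Let $H=H^s(\R^d)$ and $\|f\|_{E_R}=\|f\|_H+R^{-1}\|xf\|_H$. Let $\cL_R$ be the space of linear maps $\ell^2(\Lambda_R)\to H$, with the operator norm. Let $M$ be the space of pointwise multipliers of $H$. Since $s>d/2$, we have $W^{s,\rho}\subset M\subset L^\infty$ for $2\le\rho\le\infty$.

We use the Strichartz estimates \cite{KT}: $\|S_a(t)f\|_{L^e_tL^\rho_x}\lesssim\|f\|_{L^2}$ for $e\ge2$ and $\frac2e+\frac d\rho=\frac d2$. The operator
\[
S_a(t)\,m_ax\,S_a(-t)=m_ax+it\nabla=it\,e^{im_a|x|^2/2t}\,\nabla\, e^{-im_a|x|^2/2t}
\]
is the Galilean vector field of \cite{GV}. With Sobolev's inequality it gives
\begin{equation}\label{disp}
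\|S_a(t)f\|_{L^{2d/(d-2)}}\lesssim\frac{\|xf\|_{L^2}}{|t|},\qquad \|S_a(t)f\|_{W^{s,2d/(d-2)}}\lesssim\frac R{|t|}\|f\|_{E_R}.
\end{equation}
For $m_a=m_{b_1}+\dots+m_{b_j}$, set
\[
Q_t(f_1,\dots,f_j)=S_a(-t)\prod_{k=1}^jS_{b_k}(t)f_k,
\]
where the types $a,b$ are left implicit. The Leibniz rule gives
\begin{equation}\label{gal}
\partial_iQ_t=\sum_kQ_t(\dots,\partial_if_k,\dots),\qquad m_ax_iQ_t=\sum_kQ_t(\dots,m_{b_k}x_if_k,\dots).
\end{equation}

\subsection{Spaces in $t$}
Fix a smooth partition of unity $\sum_T\chi_T=1$ on $[0,\infty)$. Here $\chi_1$ is supported in $I_1=[-2,2]$, and $\chi_T=\chi(\cdot/T)$ is supported in $I_T=[T/2,2T]$ for $T\ge2$. Let $\tilde\chi_T$ be similar cutoffs, equal to $1$ on $I_T$ and supported in $[-4,4]$, respectively $[T/4,4T]$.

Fix $c_0\in(0,1]$. Under \eqref{Q}, we take $4c_0\le|\mu_a-\mu_{b_1}-\mu_{b_2}|$ for all quadratic terms of the equation. For continuous functions of time with values in a Banach space $E$, and with a hat denoting the Fourier transform in time, set
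\begin{gather*}
\|f\|_{Y_T(E)}=\|\widehat{\tilde\chi_Tf}\|_{L^1(\R;E)}+\|\widehat{\tilde\chi_Tf}\|_{L^2(|\tau|\ge c_0;E)},\qquad\|f\|_{Y(E)}=\sup_T\|f\|_{Y_T(E)},\\
\cN_T(F)=\int\frac{\|\widehat F(\tau)\|_E}{|\tau|+1/T}\,d\tau+\|\jb\tau^{-1}\widehat F\|_{L^2(\R;E)}.
\end{gather*}
On $I_T$, $f$ is a superposition of functions $e^{i\tau t}f_\tau$ with $\int\|f_\tau\|_E\,d\tau\lesssim\|f\|_{Y_T(E)}$. In particular $Y(E)$ controls $\sup_{t\geq0}\|f(t)\|_E$.

The remainder will lie in the Banach space $Z\subset Y(H)$ with norm
\[
\|w\|_Z=\inf\Big\{\sum_RR^\gamma\|w_R\|_{Y(E_R)}\ :\ w=\sum_Rw_R\Big\}.
\]
The forward and backward Duhamel operators are $\cD=\sum_T\cD_T$ and $\cD^\infty=\sum_T\cD_T^\infty$, where
\[
\cD_T(f_1,\dots,f_j)(t)=\int_0^t\chi_T(t')Q_{t'}\big(f_1(t'),\dots,f_j(t')\big)\,dt',
\]
and $\cD_T^\infty$ is the same with $-\int_t^\infty$ in place of $\int_0^t$.

\subsection{The size of a potential}
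For a time dependent profile $f$ of type $b$, let
\[
A_T(f)=\|S_b(t)f(t)\|_{L^q(I_T;M)}+\|S_b(t)f(t)\|_{L^{2D}(I_T;M)}.
\]
If $p\ge3$, set $B_T=0$. If $p=2$, set
\[
B_T(f)=\sum_{a,c}\sum_{|\alpha|\le s}\bigg\|\,\Big\|\int\chi_T(t)e^{-i\tau t}Q_t(\partial^\alpha f(t),\cdot)\,dt\Big\|_{L^2\to L^2}\bigg\|_{L^{1/\eta}_\tau},
\]
where the first sum runs over the types with $m_a=m_b+m_c$. Finally,
\[
[f]_T=T^\eta\big(A_T(f)+B_T(f)\big).
\]

\section{The tree expansion}

\subsection{Trees}
Let $g^{(0)}=g,g^{(1)},g^{(2)},\dots$ be independent copies of the family $(g_{a,n})$. A \emph{tree} $\cT$ is a finite rooted planar tree with the following decorations.
\begin{itemize}
\item Each node has a type in $\cA$. If an inner node has type $a$ and its children have types $b$, then $\lambda_{a,b}\ne0$.
\item Each leaf $\ell$, of type $a_\ell$, has a scale $R_\ell$, an admissible family $(\varphi_{\ell,n})$ and a label $i_\ell\ge0$.
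\end{itemize}
The profile $f_\cT$ is defined recursively. At a leaf it equals $\sum_{n\in\Lambda_{R_\ell}}g^{(i_\ell)}_{a_\ell,n}\varphi_{\ell,n}$. At an inner node, we apply $\cD$ to the profiles of the children. For \emph{backward} trees we use $\cD^\infty$ at every node instead. In that case, all sums over $T$ are first truncated. The bounds of Section \ref{sec:exp} are uniform in the truncation and summable in $T$, so it can be removed.

We write $|\cT|$ for the number of leaves, $R_\cT^\pm$ for the largest and smallest scale, and
\[
\Pi_\cT=\prod_\ell R_\ell^{-\delta}.
\]
Call $\cT$ \emph{basic} if all labels are $0$ and $\varphi_{\ell,n}=\varphi_{a_\ell,n}$. The Dyson terms are
\[
f^{(k)}_a=\sum_{\cT\text{ basic},\ |\cT|=k,\text{ root of type }a}c_\cT f_\cT,
\]
where $c_\cT$ is the product of the $-i\lambda_{a,b}$ over the inner nodes. For the data $U^L$, one keeps only the trees with $R^+_\cT\le L$.

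Given a leaf $\ell$, replace its Gaussian vector by a free variable in $\ell^2(\Lambda_{R_\ell})$. This turns $f_\cT(t)$ into a random linear map $G_{\cT,\ell}(t)\in\cL_{R_\ell}$.

\subsection{Pairings}
A \emph{pairing} $\pi$ is a possibly empty set of disjoint pairs of leaves. The two leaves of a pair must have the same label, the same scale and opposite types. By \eqref{G}, the masses of the leaves add up to the mass of the root, which is nonzero. Hence \emph{some leaf is always unpaired}.

Let $\cT^\pi$ be the tree $\cT$ relabelled so that each pair, and each unpaired leaf, has a label of its own. Let $\E_\pi$ be the expectation over the copies of $g$ attached to the pairs.

\begin{lemma}\label{wick}
For every seminorm and every $\varrho\ge1$,
\[
\big\|\,\|f_\cT\|\,\big\|_\varrho\lesssim\sum_\pi\big\|\,\|\E_\pi f_{\cT^\pi}\|\,\big\|_\varrho.
\]
\end{lemma}

\begin{proof}
The profile $f_\cT$ is a finite linear combination of monomials $\prod_\ell g^{(i_\ell)}_{a_\ell,n_\ell}$, with deterministic coefficients. Wick's formula \cite{J} writes each monomial as a sum over $\pi$. The term indexed by $\pi$ is the product of the covariances of the pairs, times the Wick product of the $h\geq1$ unpaired variables. Now let $X^{(1)},\dots,X^{(h)}$ be independent copies of a centered Gaussian family, and $X=h^{-1/2}\sum_iX^{(i)}$. Then
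\[
:\!X_{\alpha_1}\cdots X_{\alpha_h}\!:\ =h^{h/2}\,\E\big[X^{(1)}_{\alpha_1}\cdots X^{(h)}_{\alpha_h}\,\big|\,X\big].
\]
The claim follows from Jensen's inequality.
\end{proof}

The next lemma says that the spatial extent of a term is set by its unpaired leaves only, however far away the paired ones are.

\begin{lemma}\label{loc}
Let $\ell$ be an unpaired leaf whose scale $R$ is the largest among the unpaired leaves, and let $\overline G=\E_\pi G_{\cT^\pi,\ell}$. Then $\partial^\alpha\overline G$ and $R^{-1}x_i\partial^\alpha\overline G$ are sums of boundedly many operators $\E_\pi G_{\cT',\ell}$. Each $\cT'$ differs from $\cT^\pi$ only in its families, which satisfy \eqref{adm} with constants independent of the scales.
\end{lemma}

\begin{proof}
By \eqref{gal}, derivatives distribute over the leaves, and they preserve admissibility. Let $a$ be the type of the root. By \eqref{gal} again, multiplication by $m_ax_i$ gives a sum over the leaves $\ell'$, in which $\varphi_{\ell',n}$ is replaced by
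\[
m_{a_{\ell'}}(x_i-n_i)\varphi_{\ell',n}+m_{a_{\ell'}}n_i\varphi_{\ell',n}.
\]
The first family is admissible. If $\ell'$ is unpaired, then $|n|\le R$, so the second is $R$ times an admissible family. If $\ell'$ is paired with $\ell''$, then $\E_\pi$ forces $n_{\ell'}=n_{\ell''}$. Since $m_{a_{\ell'}}+m_{a_{\ell''}}=0$, the second terms for $\ell'$ and $\ell''$ cancel.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{final}}\label{sec:proof}

We rely here on Propositions \ref{exp}, \ref{multi} and \ref{error}, which are proved in the next two sections. Fix an integer $N\ge\max(p,2d/\delta,2/\eta)$.

\medskip\noindent\textbf{Proof of Theorem \ref{main}.}
It suffices to treat $t\ge0$, because $\overline{u(-t)}$ solves a system of the same kind with data of the same kind. Let $\cF(f)_a=-i\sum_b\lambda_{a,b}\cD(f_{b_1},\dots,f_{b_j})$, so that the equation reads $f=\eps U+\cF(f)$. With $f^{app}=\sum_{k\le N}\eps^kf^{(k)}$ and $f=f^{app}+w$, it becomes
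\begin{equation}\label{fp}
w=\cE+\cF(f^{app}+w)-\cF(f^{app}).
\end{equation}
Here $\cE$ is the sum of $\eps^{|\cT|}c_\cT f_\cT$ over the basic trees with $|\cT|>N$ in which every child of the root carries at most $N$ leaves. The difference in \eqref{fp} is expanded multilinearly in trees and in $w$.

Set
\begin{equation}\label{triple}
|||f_\cT|||=(R_\cT^+)^\gamma\sum_T\Big([f_\cT]_T+\frac1{R_\cT^+}[xf_\cT]_T\Big),
\end{equation}
and, summing over basic trees,
\[
K_0=1+\sum_{|\cT|\le N}\Big(|||f_\cT|||+\sup_{t\ge0}\|f_\cT(t)\|_{L^r}\Big)+\sum_{N<|\cT|\le DN}\|f_\cT\|_Z.
\]
By Propositions \ref{exp} and \ref{error}, each summand is $O(\prod_\ell R_\ell^{-\delta/4})$ in $L^2(\Omega)$. This is summable over the scales. By \eqref{hyp} we get $\|K_0\|_\varrho\lesssim\varrho^{DN/2}$, so $K_0$ has a stretched exponential tail.

We have $\|\cE\|_Z\lesssim\eps^{N+1}K_0$. Suppose $\eps K_0$ is small. By Proposition \ref{multi}, the right side of \eqref{fp} is then $O(\eps K_0)$-Lipschitz on a ball of $Z$ of radius $O(\eps K_0)$. Hence it has a unique fixed point there, and
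\begin{equation}\label{wbound}
\|w\|_Z\lesssim\eps^{N+1}K_0.
\end{equation}
By uniqueness, $w_{-a}=\overline{w_a}$.

The same argument applies to the trees with $R_\cT^+\le L$, and gives $w^L$. All sums over trees converge absolutely, so $w^L\to w$ in $Z$. For finite $L$ the profile $f^L$ is continuous in $H$, so it is the profile of the unique $H^s$ solution.

The finiteness of $K_0$ shows that $f^L\to f$ in $C_b([0,\infty);L^r)$ and that $u^L\to u$ in $L^{2D}_{loc}([0,\infty);M)$. We may therefore pass to the limit in the equation.

Each $f_\cT$ with $|\cT|\ge2$, and $w$ and $w^L$ as well, is a sum, convergent in $Y(H)$, of functions which are constant for large $t$. They thus have limits in $H$ as $t\to\infty$. This gives scattering for $u^L$, and for $u$ by uniform convergence. Finally, $f^{(k)}=0$ for $1<k<p$, which gives \eqref{stab} with $K=CK_0$. \qed

\medskip\noindent\textbf{Proof of Theorem \ref{final}.}
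We use backward trees and $\eps=1$. Let $\|w\|_W=\sup_TT\|w\|_{Y_T(H)}$. Since $N\eta\ge2$, Proposition \ref{exp} and \eqref{scales} below show that, almost surely, the sum defining $\cE$ converges absolutely in $W$. Moreover $\sum_T\sum_{|\cT|\le N}[f_\cT]_T<\infty$ almost surely.

In the difference in \eqref{fp}, we replace $\cD$ by $\sum_{T\ge T_0}\cD^\infty_T$. This does not change the equation for $t\ge T_0$. Consider the ball of $W$ of radius $2\|\cE\|_W+1$, where the norm of $\cE$ is understood as the sum of the norms of its terms. Since $H\subset M$, we have $T^\eta A_T(w)\lesssim T^{\eta-1/2}\|w\|_W$.

Lemmas \ref{lin} and \ref{atoms}(iii) now bound the $\cN_T$ norm of each integrand by $\sigma_TT^{-1}\|w\|_W$, for a summable sequence $(\sigma_T)$. The same holds for differences. By Lemma \ref{duh}, $\|\cD_T^\infty(\cdots)\|_W\lesssim T\cN_T$. The map is therefore a contraction once $\sum_{T\ge T_0}\sigma_T$ is small. This is uniform in $L$, and we let $L\to\infty$ as before. Finally, $w$ and every backward tree with $|\cT|\ge2$ tend to $0$ as $t\to\infty$. \qed

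\section{Estimates on the expansion}\label{sec:exp}

\begin{proposition}\label{exp}
For every tree with $k$ leaves and every $\varrho<\infty$,
\begin{align}
\big\|[f_\cT]_T\big\|_\varrho&\lesssim T^{-\eta}\,\Pi_\cT,\label{ea}\\
\big\|\,\|f_\cT\|_{Y(H)}\big\|_\varrho&\lesssim(R_\cT^-)^{d/2}\,\Pi_\cT,\label{eb}\\
\big\|\sup_{t\ge0}\|f_\cT(t)\|_{L^r}\big\|_\varrho&\lesssim\Pi_\cT.\label{ec}
\end{align}
Estimates \eqref{ea} and \eqref{eb} also hold for $xf_\cT/R_\cT^+$. For backward trees, \eqref{ea} holds with $T^{-\eta k}$, and \eqref{eb} holds for $Y_T(H)$ with the extra factor $T^{-\eta(k-1)}$.
\end{proposition}

\subsection{Gaussian series}

\begin{lemma}\label{gauss}
Let $G(t)$ be deterministic, with $\sum_{|\alpha|\le s}\|\partial^\alpha G\|_{Y_T(\ell^2(\Lambda_R)\to E_R)}\le1$. Let $g$ be a standard complex Gaussian vector indexed by $\Lambda_R$. Then
\[
\big\|[Gg]_T\big\|_\varrho\lesssim R^{1/q+\delta}\,T^{-\eta}.
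\]
\end{lemma}

\begin{proof}
We may assume that $\varrho$ is large. Let $(e_n)$ be the standard basis of $\ell^2(\Lambda_R)$.

\smallskip\noindent\textbf{Step 1.} \emph{The bound for $A_T$.} For $t\in I_T$ and $|\alpha|\le s$, let
\[
V(x)=\sum_n|\partial^\alpha S_b(t)G(t)e_n(x)|^2.
\]
Then $\int V\lesssim R^d$. Moreover $\|V\|_{L^\infty}^{1/2}$ is the norm of $\partial^\alpha S_b(t)G(t)$ from $\ell^2$ to $L^\infty$. By \eqref{disp} and Sobolev's embedding, it is $\lesssim\min(1,R/T)$. Hence
\[
\E\|\partial^\alpha S_b(t)G(t)g\|_{L^\varrho}^\varrho\lesssim\int V^{\varrho/2}\lesssim R^d\min(1,R/T)^{\varrho-2}.
\]
For large $\varrho$, this gives
\[
\big\|\,\|S_b(t)G(t)g\|_M\big\|_\varrho\lesssim R^{\delta/2}(R/T)^{1/q+\delta/2}.
\]
Integrating over $I_T$ with Minkowski's inequality, we get $\|A_T(Gg)\|_\varrho\lesssim R^{1/q+\delta}T^{-\delta/2}$.

\smallskip\noindent\textbf{Step 2.} \emph{The bound for $B_T$}, when $p=q=2$ and $d=3$. A factor $e^{i\tau't}$ in $G$ only translates $\tau$. By Minkowski's inequality, it is thus enough to consider a time independent $G$ with $\|\jb{x/R}G\|_{\ell^2\to L^2}\le1$.

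Let $X_n=\Gamma_{T,\tau}(Ge_n,\cdot)$, in the notation of Appendix \ref{app:bil}. Let $v$ be the larger of the norms of $\sum X_n^*X_n$ and $\sum X_nX_n^*$. Estimate \eqref{b4} gives $v\lesssim R$. Summing \eqref{b1} and \eqref{b2} over $n$ gives $v\lesssim R^3\vartheta^{-1/2}$ and $v\lesssim R^5T^{-1/2}$. Since $\vartheta\gtrsim\jb\tau$ for large $|\tau|$,
\[
v\lesssim R\min\big(1,\ R^2\jb\tau^{-1/2},\ R^4T^{-1/2}\big)\le R^{1+3\delta/2}(T\jb\tau)^{-\delta/8}.
\]
By \eqref{b3}, both sums have trace $\lesssim R^3T\jb\tau$. So \eqref{nck} yields, for large $\varrho$,
\[
\big\|\,\|\Gamma_{T,\tau}(Gg,\cdot)\|_{L^2\to L^2}\big\|_\varrho\lesssim v^{\frac12-\frac1\varrho}\big(R^3T\jb\tau\big)^{\frac1\varrho}\lesssim R^{\frac12+\delta}(T\jb\tau)^{-2\eta}.
\]
Since $\jb\tau^{-2\eta}\in L^{1/\eta}$, Minkowski's inequality gives $\|B_T(Gg)\|_\varrho\lesssim R^{1/2+\delta}T^{-2\eta}$.
\end{proof}

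\subsection{Proof of Proposition \ref{exp}}
We argue by induction on $k$. The statement is proved for all labels and all constants $C_\alpha$ at once. Assume \eqref{ea}, with its backward version, for trees with fewer than $k$ leaves.

\smallskip\noindent\textbf{Step 1.} \emph{Propagation from a leaf to the root.} Let $\ell$ be a leaf of scale $R$, and $G=G_{\cT,\ell}$. If $k\ge2$, let $F_T$ be the integrand of $\cD_T$, or of $\cD^\infty_T$, at the root of $G$. If $k=1$, let $F_T=0$. We claim that
\begin{equation}\label{path}
\big\|\,\|G\|_{Y(\cL_R)}\big\|_\varrho+\sum_T\|\cN_T(F_T)\|_\varrho\lesssim R^{-\kappa}\log^k(2R)\prod_{\ell'\ne\ell}R_{\ell'}^{-\delta}.
\end{equation}
For backward trees we claim the same bound for $\|G\|_{Y_T(\cL_R)}$, with the extra factor $T^{-\eta(k-1)}$.

At the leaf, the map $c\mapsto\sum c_n\varphi_{\ell,n}$ has norm $\lesssim R^{-\kappa}$, since the supports have bounded overlap. Now move up the path from $\ell$ to the root. At each node, the children off the path carry fewer than $k$ leaves, so \eqref{ea} applies to them. By Lemma \ref{lin} and H\"older's inequality in $\Omega$, the norm $\cN_T$ at this node is bounded by the previous bound, times $T^{-\eta}\log(2R)$, times the factors $\Pi$ of these children. No independence is needed here. Lemma \ref{duh} and summation over $T$ give \eqref{path}.

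In the backward case, a child off the path with $k'$ leaves contributes $T^{-\eta k'}$. These powers accumulate, because $\cD_T^\infty$ does not contribute to $Y_{T'}$ when $T'\ge8T$.

\smallskip\noindent\textbf{Step 2.} \emph{Proof of \eqref{ea}.} By Lemma \ref{wick}, it suffices to bound $\E_\pi f_{\cT^\pi}$. With $\ell$, $R$ and $\overline G$ as in Lemma \ref{loc}, this term equals $\overline Gg'$. Here $g'$ is the Gaussian vector of $\ell$, and it is independent of $\overline G$. By Lemma \ref{loc}, Jensen's inequality and \eqref{path},
\[
\sum_{|\alpha|\le s}\big\|\,\|\partial^\alpha\overline G\|_{Y_T(\ell^2\to E_R)}\big\|_\varrho\lesssim R^{-\kappa}\log^k(2R)\prod_{\ell'\ne\ell}R_{\ell'}^{-\delta},
\]
with the extra factor $T^{-\eta(k-1)}$ in the backward case. We apply Lemma \ref{gauss} conditionally on $\overline G$. This gives \eqref{ea}, because
\[
R^{1/q+\delta-\kappa}\log^k(2R)=R^{-2\delta}\log^k(2R)\lesssim R^{-\delta}.
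\]
The induction is now closed.

\smallskip\noindent\textbf{Step 3.} \emph{Proof of \eqref{eb}.} The profile at a leaf of smallest scale has norm $\lesssim(R_\cT^-)^{d/2-\kappa}$ in $L^\varrho(\Omega;H)$. We propagate it to the root as in Step 1, with $H$-valued functions. Since $\kappa\ge\delta$, this gives \eqref{eb} and its backward version. By \eqref{gal}, $xf_\cT/R_\cT^+$ is a sum of $k$ profiles of trees with the same scales, so it obeys \eqref{ea} and \eqref{eb} too.

\smallskip\noindent\textbf{Step 4.} \emph{Proof of \eqref{ec}.} Let $G_0\in\cL_R$ be deterministic and of norm $1$. The function $V=\sum_n|G_0e_n|^2$ satisfies $V\lesssim1$ and $\int V\lesssim R^d$. Therefore
\[
\big\|\,\|G_0g\|_{L^r}\big\|_\varrho\lesssim\|V^{1/2}\|_{L^r}\lesssim R^{d/r}=R^{1/q}.
\]
This settles $k=1$. For $k\ge2$, Lemma \ref{wick} and Jensen's inequality reduce matters to $f_{\cT^\pi}=Gg'$, where $g'$ belongs to an unpaired leaf and is independent of $G$. Lemma \ref{duh} with $E=L^r$ bounds $\sup_t\|Gg'\|_{L^r}$ by $\sum_T\cN_T(F_Tg')$. Conditionally on $G$, this sum is $\lesssim R^{1/q}\sum_T\cN_T(F_T)$ in $L^\varrho$, by Minkowski's inequality. We conclude with \eqref{path}. \qed

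\section{Control of the remainder}

\subsection{The remainder as a potential}

\begin{lemma}\label{atoms}
Let $F=\chi_TQ_t(w,h)$ in (ii) and (iii), where $p=2$.
\begin{enumerate}
\item[(i)] $T^\eta A_T(w)\lesssim R^\gamma T^{-\eta}\|w\|_{Y(E_R)}$.
\item[(ii)] Under \eqref{Q}, for the quadratic terms of the equation,
\[
\cN_T(F)\lesssim R^\gamma T^{-\eta}\|w\|_{Y(E_R)}\|h\|_{Y(H)}.
\]
\item[(iii)] Without \eqref{Q}, $\cN_T(F)\lesssim T^{1/4}\|w\|_{Y_T(H)}\|h\|_{Y_T(H)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By superposition we may take $w$ independent of time. Strichartz estimates give $A_T(w)\lesssim\|w\|_H$. For $T\ge2$, \eqref{disp} gives $A_T(w)\lesssim RT^{-1/2}\|w\|_{E_R}$. Hence $A_T(w)\lesssim R^\gamma T^{-\gamma/2}\|w\|_{E_R}$, and $\gamma/2\geq2\eta$.

(ii) Let $\phi=\|\widehat{\tilde\chi_Tw}\|_{E_R}$, $\psi=\|\widehat{\tilde\chi_Th}\|_H$ and $\varsigma=(1-\gamma)/4$. The Leibniz rule and a geometric mean of \eqref{b1} and \eqref{b2} give
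\[
\|\widehat F(\tau)\|_H\lesssim R^\gamma T^{-\gamma/4}\iint|\tau-\tau_1-\tau_2-\nu|^{-\varsigma}\phi(\tau_1)\psi(\tau_2)\,d\tau_1d\tau_2.
\]
Split $|z|^{-\varsigma}=k_1+k_2$, where $k_1\in L^1\cap L^2$ is its restriction to $|z|\le c_0$, and $k_2\lesssim\jb z^{-\varsigma}$. Uniformly in $y\in\R$,
\[
\big\|\jb\tau^{-1}|\tau-y|^{-\varsigma}\big\|_{L^2_\tau}+\int\frac{k_2(\tau-y)}{|\tau|+1/T}\,d\tau+\int_{|\tau|\ge c_0}\frac{k_1(\tau-y)}{|\tau|}\,d\tau\lesssim\log(2T).
\]
There remains the contribution of $k_1$ for $|\tau|<c_0$. There $|\tau_1+\tau_2|\ge|\nu|-2c_0\ge2c_0$, so $|\tau_1|\geq c_0$ or $|\tau_2|\ge c_0$. By the Cauchy--Schwarz inequality in that variable, the double integral is at most a constant times
\[
\|\phi\|_{L^2(|\tau|\ge c_0)}\|\psi\|_{L^1}+\|\phi\|_{L^1}\|\psi\|_{L^2(|\tau|\ge c_0)}.
\]
Integration in $\tau$ costs $\log(2T)$, and $T^{-\gamma/4}\log(2T)\lesssim T^{-\eta}$.

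(iii) Use \eqref{b1} alone. The first part of $\cN_T$ is controlled by
\[
\sup_y\int(|\tau|+1/T)^{-1}(|\tau-y|+1/T)^{-1/4}\,d\tau\lesssim T^{1/4},
\]
and the second part is bounded as in (ii).
\end{proof}

\subsection{The linearized operator and the nonlinear terms}

\begin{proposition}\label{multi}
Assume \eqref{Q} and $\lambda_{a,b}\neq0$. Suppose that each of $f_1,\dots,f_j$ is either the profile of a tree or an element of $Z$, and that at least one is of the second kind. Then, with the notation \eqref{triple},
\[
\|\cD(f_1,\dots,f_j)\|_Z\lesssim\prod_{\text{trees}}|||f_i|||\ \prod_{\text{others}}\|f_i\|_Z.
\]
\end{proposition}

\begin{proof}
By the definition of $Z$, we may assume that each factor of the second kind is a single piece $w_i\in Y(E_{R_i})$. Let $R$ be the largest of the $R_i$ and of the $R^+_\cT$. It suffices to bound
\[
R^\gamma\|\cD(\cdots)\|_{Y(H)}+R^{\gamma-1}\|x\cD(\cdots)\|_{Y(H)}.
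\]
Choose an index $i_0$ of the second kind, and put any $h\in Y(H)$ in that slot. Lemmas \ref{duh}, \ref{lin} and \ref{atoms}(i),(ii) give
\[
\|\cD(\dots,h,\dots)\|_{Y(H)}\lesssim\|h\|_{Y(H)}\prod_{\text{trees}}\Big(\sum_T[f_i]_T\Big)\prod_{i\ne i_0}R_i^\gamma\|w_i\|_{Y(E_{R_i})}.
\]
For the first term, we choose $i_0$ with the largest $R_i$, and use $R^\gamma\le R_{i_0}^\gamma\prod(R_\cT^+)^\gamma$. For the second term, we distribute $x$ by \eqref{gal}. If it falls on a tree, we keep the same $i_0$ and use $R_\cT^+\le R$. If it falls on $w_i$, we take $i_0=i$ and $h=xw_i$, and use $R^{\gamma-1}R_i\le R_i^\gamma$.
\end{proof}

\subsection{The error term}

\begin{proposition}\label{error}
If $|\cT|\ge2d/\delta$, then $\big\|\,\|f_\cT\|_Z\big\|_\varrho\lesssim\prod_\ell R_\ell^{-\delta/4}$.
\end{proposition}

\begin{proof}
We have $\|f_\cT\|_Z\le(R_\cT^+)^\gamma\|f_\cT\|_{Y(E_{R_\cT^+})}$. Apply \eqref{eb} to $f_\cT$ and to $xf_\cT$, and note that
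\begin{equation}\label{scales}
(R_\cT^+)^\gamma(R_\cT^-)^{d/2}\,\Pi_\cT\le\prod_\ell R_\ell^{\gamma+\frac d{2|\cT|}-\delta}\le\prod_\ell R_\ell^{-\delta/4}.\qedhere
\end{equation}
\end{proof}

\section{The counterexample}\label{sec:sharp}

We prove Proposition \ref{sharp}. Let $\varphi_n=\varphi(\cdot-n)$, let $f^{(k)}$ be the Dyson terms for the data $U^L$, and set
\[
\Sigma=\E\big[\bar g_0\jb{f^{(q+1)}(\infty),\varphi}\big].
\]
We first show that there is $t_0$ such that, for large $L$,
\begin{equation}\label{low}
|\Sigma|\gtrsim\int_{t_0}^Lt^{-\kappa q}\,dt.
\end{equation}
Part (1) then follows from the Cauchy--Schwarz inequality.

\smallskip\noindent\textbf{Step 1.} \emph{Proof of \eqref{low} for \eqref{nls}.} Let
\[
\rho(t,x)=\E|S_1(t)U^L(x)|^2=\sum_{|n|\le L}\jb n^{-2\kappa}|S_1(t)\varphi_n(x)|^2.
\]
Gaussian integration by parts gives
\[
|\Sigma|=\big(\tfrac q2+1\big)!\int_0^\infty\!\!\int\rho^{q/2}\,|S_1(t)\varphi|^2\,dx\,dt.
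\]
We have $|S_1(t)\varphi(x)|=t^{-d/2}\big(|\hat\varphi(x/t)|+O(1/t)\big)$, where $\hat\varphi$ is the unitary Fourier transform, and $\hat\varphi(0)\ne0$. So there is $c_1\le\frac12$ such that $|S_1(t)\varphi|\gtrsim t^{-d/2}$ for $|x|\le c_1t$ and $t\ge t_0$. If also $t\le L$, summing over $|n-x|\le c_1t$ gives $\rho\gtrsim t^{-2\kappa}$ on this ball. This proves \eqref{low}.

\smallskip\noindent\textbf{Step 2.} \emph{Proof of \eqref{low} for \eqref{shg}.} Let $Q_t(f,h)=S_2(-t)\big(S_1(t)f\cdot S_1(t)h\big)$. Iterating the equation twice,
\[
\jb{f^{(3)}(\infty),\varphi}=-\frac12\iint_{0<t'<t}\jb{Q_{t'}(U^L,U^L),Q_t(U^L,\varphi)}\,dt'\,dt.
\]
The integrals converge, since $\|Q_t\|_{L^2}\lesssim_L\jb t^{-3/2}$ on these data. Wick's formula and symmetrization in $(t,t')$ give
\[
\operatorname{Re}\Sigma=-\frac12\sum_{|n|\le L}\jb n^{-2\kappa}\|\Phi_n\|_{L^2}^2,\qquad\Phi_n=\int_0^\infty Q_t(\varphi_n,\varphi)\,dt.
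\]
Let $\Psi_\xi(\zeta)=\hat\varphi(\frac\xi2+\zeta)\hat\varphi(\frac\xi2-\zeta)$. By \eqref{four} below,
\[
|\widehat{\Phi_n}(\xi)|=c\,\Big|\int\frac{e^{-in\cdot\zeta}\,\Psi_\xi(\zeta)}{|\zeta|^2-\mu-i0}\,d\zeta\Big|.
\]
The integral is the value at $-n$ of the convolution of $e^{i\sqrt\mu|x|}/|x|$ with a function in $C_c^\infty$. Uniformly for $|\xi|\le1$, therefore,
\[
|\widehat{\Phi_n}(\xi)|=c'|n|^{-1}\big|\Psi_\xi(\sqrt\mu\,n/|n|)\big|+O(|n|^{-2}).
\]
Since $\hat\varphi$ is analytic and nonzero, $\int_{|\xi|\le1}|\Psi_\xi(\sqrt\mu\,\omega)|^2d\xi$ is a positive continuous function of $\omega\in\mathbb S^2$. Hence $\|\Phi_n\|_{L^2}^2\gtrsim|n|^{-2}$ for large $n$. Summing over $n\in\mathbb Z^3$ gives \eqref{low}.

\smallskip\noindent\textbf{Step 3.} \emph{The nonlinear solution.} Let $\kappa<1/q$, $\eps'=\eps^{\theta/(q+1)}$ and $\kappa'=1/q+\delta'$, where $\delta'>0$. Choose $L$ with $L^{\kappa'-\kappa}\approx\eps'/\eps$. As $L\lesssim\eps^{-1/(1/q-\kappa)}$, we can fix $\delta'$ so small that $L^{q\delta'}\lesssim(\eps')^{-1/2}$.

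We have $\eps U^L=\eps'U'$, where $U'$ is built from a family which is admissible for $\kappa'$, uniformly in $\eps$. Apply Section \ref{sec:proof} to $\eps'U'$, with $N$ so large that $(\eps')^N\le\eps(\eps')^{q+1}$. By \eqref{wbound}, with probability $1-o(1)$ the solution scatters and
\[
\jb{f^+-\eps U^L,\varphi}=X+O\big(\eps(\eps')^{q+1}\big),\qquad X=\sum_{2\le k\le N}\eps^k\jb{f^{(k)}(\infty),\varphi}.
\]
We now estimate $\E[\bar g_0X]$ term by term.
\begin{itemize}
\item The terms with $k\le q$ do not contribute. They vanish for \eqref{nls}, and the term $k=2$ for \eqref{shg} is even in $g$.
\item By \eqref{low}, the term $k=q+1$ has modulus
\[
\gtrsim\eps^{q+1}L^{1-\kappa q}\approx\eps(\eps')^qL^{-q\delta'}\gtrsim\eps(\eps')^{q+1/2}.
\]
\item For $k\ge q+2$, Wick's formula pairs $\bar g_0$ with one leaf. We may give this leaf a new label and restrict its family to $n=0$, where the cell of $U'$ is $(\eps/\eps')\varphi$. By \eqref{ec}, the contribution is $O(\eps(\eps')^{k-1})$.
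\end{itemize}
Thus $\|X\|_2\gtrsim\eps(\eps')^{q+1/2}$. By \eqref{hyp} and the Paley--Zygmund inequality, $|X|\ge\frac12\|X\|_2$ with probability bounded below. Since $\eps(\eps')^{q+1}=\eps^{1+\theta}$, part (2) follows. \qed

\appendix

\section{Duhamel estimates}

\begin{lemma}\label{duh}
Let $F$ be continuous, $E$-valued and supported in $I_T$. Then $f(t)=\int_0^tF$ and $f(t)=\int_t^\infty F$ both satisfy $\|f\|_{Y(E)}\lesssim\cN_T(F)$. In the second case, $\|f\|_{Y_{T'}(E)}=0$ for $T'\ge8T$.
\end{lemma}

\begin{proof}
Take $\psi\in C_c^\infty(\R)$ equal to $1$ on $[0,40]$, and let $h_T(t)=\mathbf 1_{t>0}\,\psi(t/T)$. Then $|\widehat{h_T}(\tau)|\lesssim(|\tau|+1/T)^{-1}$, and $\int_{-\infty}^tF=h_T*F(t)$ for $t\le38T$.

The Fourier transform of $h_T*F$ is $O(\cN_T(F))$ in $L^1$ and in $L^2(|\tau|\ge c_0/2)$. In particular, the constants $\int_{-\infty}^0F$ and $\int_\R F$ are $O(\cN_T(F))$. On the support of $\tilde\chi_{T'}$, $f$ equals a constant $\pm\,h_T*F$ if $T'\le4T$, and a constant if $T'\ge8T$. The last constant is $0$ in the second case. Finally, $\widehat{\tilde\chi_{T'}}$ is bounded in $L^1$ and in $L^2(|\tau|\ge c_0/2)$, uniformly in $T'$. We conclude by Young's inequality.
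\end{proof}

\begin{lemma}\label{lin}
Let $p\le j\le D$, and let $h$ take values in $\cL_R$, or in $H$, in which case we put $R=1$. Then $F=\chi_TQ_t(f_1,\dots,f_{j-1},h)$ satisfies
\[
\cN_T(F)\lesssim\log(2R)\,\|h\|_{Y_T}\prod_{i<j}[f_i]_T.
\]
If $j\ge3$, each $[f_i]_T$ may be replaced by $T^\eta A_T(f_i)$.
\end{lemma}

\begin{proof}
If $j=2$, write $h$ on $I_T$ as a superposition of functions $e^{i\tau't}h_{\tau'}$. The Leibniz rule and Minkowski's inequality give $\|\widehat F\|_{L^{1/\eta}}\lesssim B_T(f_1)\|h\|_{Y_T}$. H\"older's inequality gives $\cN_T(F)\lesssim T^\eta\|\widehat F\|_{L^{1/\eta}}$.

If $j\ge3$, both $j-1$ and $2(j-1)$ lie in $[q,2D]$. By H\"older's inequality,
\[
\|F\|_{L^1_t}+\|F\|_{L^2_t}\lesssim\|h\|_{Y_T}\prod_{i<j}A_T(f_i).
\]
On $\cL_R$, the operator norm and the Hilbert--Schmidt norm differ by a factor $O(R^{d/2})$. Plancherel's theorem thus gives $\|\widehat F\|_{L^2}\lesssim R^{d/2}\|F\|_{L^2}$. Splitting the integral in $\cN_T$ at $|\tau|=R^d$, we get
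\[
\cN_T(F)\lesssim\log(2TR)\|F\|_{L^1}+\|F\|_{L^2}.\qedhere
\]
\end{proof}

\section{Bilinear bounds in dimension three}\label{app:bil}

Let $d=3$, $m_a=m_b+m_c$ and $\nu=\mu_a-\mu_b-\mu_c$. For $f$ and $h$ independent of time, set
\[
\Gamma_{T,\tau}(f,h)=\int\chi_T(t)e^{-i\tau t}Q_t(f,h)\,dt,\qquad\vartheta=|\tau-\nu|+\frac1T.
\]
In this appendix, $\|\cdot\|$ applied to a function is its $L^2(\R^3)$ norm.

\begin{lemma}
We have
\begin{align}
\|\Gamma_{T,\tau}(f,h)\|&\lesssim\vartheta^{-1/4}\|f\|\,\|h\|,\label{b1}\\
\|\Gamma_{T,\tau}(f,h)\|&\lesssim T^{-1/4}\|\jb xf\|\,\|h\|,\label{b2}\\
\|\Gamma_{T,\tau}(f,\cdot)\|_{\mathfrak S^2}^2&\lesssim T\vartheta^{1/2}\|f\|^2.\label{b3}
\end{align}
If $\|\jb{x/R}G\|_{\ell^2\to L^2}\le1$ and $X_n=\Gamma_{T,\tau}(Ge_n,\cdot)$, then
\begin{equation}\label{b4}
\Big\|\sum_nX_n^*X_n\Big\|_{L^2\to L^2}+\Big\|\sum_nX_nX_n^*\Big\|_{L^2\to L^2}\lesssim R.
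\end{equation}
\end{lemma}

\begin{proof}
Let $\fb=m_b/m_a$, $\fc=m_c/m_a$ and $\sigma=m_a/(2m_bm_c)$. These are nonzero, and $\fb+\fc=1$. In the spatial Fourier variable,
\begin{equation}\label{four}
\widehat{Q_t(f,h)}(\xi)=(2\pi)^{-3/2}\int e^{it(\nu-\sigma|\zeta|^2)}\hat f(\fb\xi+\zeta)\,\hat h(\fc\xi-\zeta)\,d\zeta.
\end{equation}
So $\Gamma_{T,\tau}$ has the same form, with a radial multiplier of modulus
\[
\Theta(|\zeta|)=|\widehat{\chi_T}(\tau-\nu+\sigma|\zeta|^2)|\lesssim T\jb{T(\tau-\nu+\sigma|\zeta|^2)}^{-10}.
\]
Taking $\rho^2$ as the integration variable, we find
\begin{equation}\label{rad}
\int_0^\infty\rho\,\Theta\,d\rho\lesssim1,\qquad\int_0^\infty\rho^{1/2}\Theta\,d\rho\lesssim\vartheta^{-1/4},\qquad\int_0^\infty\rho^2\Theta^2\,d\rho\lesssim T\vartheta^{1/2}.
\end{equation}
We also use a classical fact. For real $\rho,\rho'\neq0$, the image of the measure $d\omega\,d\omega'$ on $\mathbb S^2\times\mathbb S^2$ under $(\omega,\omega')\mapsto y=\rho\omega+\rho'\omega'$ has density at most
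\begin{equation}\label{arch}
\frac{2\pi}{|\rho\rho'|\,|y|}.
\end{equation}
Indeed, this image is radial, and $\omega\cdot\omega'$ is uniformly distributed in $[-1,1]$.

\smallskip\noindent\underline{Proof of \eqref{b1}.} For $F_1,F_2\ge0$ of norm $1$, let
\[
\mathcal I_\rho(\xi)=\int_{\mathbb S^2}F_1(\fb\xi+\rho\omega)F_2(\fc\xi-\rho\omega)\,d\omega.
\]
Expand $\|\mathcal I_1\|^2$ as an integral over $(\xi,\omega,\omega')$, and let $c_2=1/(2|\fb|)$.

Where $|\omega-\omega'|\ge c_2$, we bound the integrand by
\[
F_1(\fb\xi+\omega)^2F_1(\fb\xi+\omega')^2+F_2(\fc\xi-\omega)^2F_2(\fc\xi-\omega')^2.
\]
By \eqref{arch}, $\omega-\omega'$ has a bounded density in this region, so the contribution is $O(1)$.

Where $|\omega-\omega'|<c_2$, we bound the integrand by $F_1(\fb\xi+\omega)^2F_2(\fc\xi-\omega')^2$ plus the symmetric term. With $z=\fb\xi+\omega$, the argument of $F_2$ is $(\fc z-\fc\omega-\fb\omega')/\fb$. Here $|\fc\omega+\fb\omega'|\ge\frac12$, so \eqref{arch} again gives $O(1)$.

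By scaling, $\|\mathcal I_\rho\|\lesssim\rho^{-3/2}$. Now \eqref{b1} follows from polar coordinates, Minkowski's inequality and \eqref{rad}.

\smallskip\noindent\underline{Proof of \eqref{b2}.} For $T=1$ use \eqref{b1}. For $T\ge2$, we pair with $h'\in L^2$ and get at most
\[
\int_{I_T}\|S_b(t)f\|_{L^6}\|S_c(t)h\|_{L^{12/5}}\|S_a(t)h'\|_{L^{12/5}}\,dt\lesssim T^{-1}\,T^{3/4}\,\|xf\|\,\|h\|\,\|h'\|.
\]
We used \eqref{disp} and the $L^8_tL^{12/5}_x$ Strichartz estimate.

\smallskip\noindent\underline{Proof of \eqref{b3}.} By \eqref{four}, the left side is a constant times $\|f\|^2\int\Theta^2d\zeta$. Use \eqref{rad}.

\smallskip\noindent\underline{Proof of \eqref{b4}.} Polar coordinates, \eqref{arch} and \eqref{rad} give
\begin{equation}\label{shell}
\int\Theta(|\zeta|)\,\Theta(|\zeta+y|)\,d\zeta\lesssim\frac1{|y|}\qquad\text{for a.e. }y.
\end{equation}
The Fourier transform of $\jb{x/R}^{-2}$ is a constant times $k_R(y)=R^2e^{-R|y|}/|y|$. For $h\in L^2$,
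\begin{align*}
\sum_n\|X_nh\|^2&\le\big\|\Gamma_{T,\tau}(\jb{x/R}^{-1}\,\cdot\,,h)\big\|_{\mathfrak S^2}^2\\
&\lesssim\iiint\Theta(|\zeta|)\Theta(|\zeta'|)\,|\hat h(\fc\xi-\zeta)|\,|\hat h(\fc\xi-\zeta')|\,k_R(\zeta-\zeta')\,d\xi\,d\zeta\,d\zeta'.
\end{align*}
We apply the Cauchy--Schwarz inequality in $\xi$, and then \eqref{shell}. This gives $\|h\|^2\int k_R(y)|y|^{-1}dy\lesssim R\|h\|^2$.

For the adjoints, let $\xi_b$ and $\xi_c$ be the two input frequencies, so that $\zeta=\fc\xi_b-\fb\xi_c$. In the same way,
\[
\sum_n\|X_n^*h\|^2\lesssim\iiint\Theta(|\zeta|)\Theta(|\zeta+\fc y|)\,|\hat h(\xi_b+\xi_c)|\,|\hat h(\xi_b+\xi_c+y)|\,k_R(y)\,d\xi_b\,d\xi_c\,dy.
\]
In the variables $(\xi_b+\xi_c,\zeta,y)$, the same two steps bound this by $R\|h\|^2$.
\end{proof}

\end{document}
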